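\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Que}[Thm]{Question}
\newtheorem{Cl}{Claim}[Thm]
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exm}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}
\renewcommand\labelenumi{(\roman{enumi})}

\newcommand\Ch{\mathrm{Ch}}
\newcommand\Dep{\mathrm{Dep}}
\newcommand\dep{\mathrm{dep}}
\newcommand\tr{\mathrm{tr}}
\newcommand\first{\mathrm{first}}
\newcommand\src{\mathcal S}
\newcommand\F{\mathbb F}
\newcommand\Z{\mathbb Z}
\newcommand\ep{\varepsilon}
\newcommand\fii{\varphi}
\newcommand\hv[1]{\langle#1\rangle}

\title{Interpolation and a size hierarchy for bounded-depth proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

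\begin{abstract}
We show that bounded-depth Frege systems have a form of feasible interpolation. Consider the statement that two states of different types are joined by a long chain of random self-reductions. A refutation of size $S$ and depth $d$ yields a circuit of depth $d+O(1)$ and size almost linear in $S$ that tells apart random chains of the two types. Circuit lower bounds thus transfer to proofs as a black box. The main application is a tight size hierarchy: for every function $S$ with $N\le S(N)\le2^{N^{o(1)}}$, there are $4$-CNFs of size $\Theta(N)$ that have DNF-resolution refutations of size $S^{1+o(1)}$, and need size $S^{1-o(1)}$ in Frege systems of every constant depth. For relativized bounded arithmetic, this means that induction on more complex formulas is no substitute for longer numbers.
\end{abstract}

\section{Introduction}

A proof by induction is built around an invariant, and fragments of bounded arithmetic differ in the invariants they allow. One can limit their quantifier complexity, their parameters, or the size of the numbers they speak about. Je\v r\'abek~\cite{ej} gave a nearly complete map of the systems obtained by the first two restrictions. As his separation results illustrate, the difficult comparisons concern sentences of low complexity. Such a sentence does not mention any complicated invariant, and one has to show that every proof must come up with one anyway. For theories with an uninterpreted predicate~$\alpha$, the Paris--Wilkie translation~\cite{pw} turns this task into lower bounds on bounded-depth Frege refutations of CNFs.

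Lower bounds of this kind go back to Ajtai~\cite{ajtai}. They were made exponential by Pitassi, Beame, and Impagliazzo~\cite{pbi} and Kraj\'\i\v cek, Pudl\'ak, and Woods~\cite{kpw}, and their dependence on the depth was improved by H\aa stad~\cite{has:grid}, among others. These arguments are modelled on circuit lower bounds, but they do not follow from them: each needs its own switching lemma, for restrictions that respect the formula being refuted. (Kraj\'\i\v cek~\cite{kra:depth} borrows a switching lemma directly from circuit complexity, but there the hard functions are written into the formulas.) The usual way to deduce proof lower bounds from circuit lower bounds is feasible interpolation~\cite{kra:int}. It fails for bounded-depth Frege under a cryptographic assumption, by Bonet et al.~\cite{bdgmp}.

As a result, we know much less about proofs than about circuits. A basic example is the \emph{size hierarchy}. Rossman~\cite{ros} proved that the $k$-clique function, a DNF of size $O(n^k)$, needs circuits of size $n^{k/4}$ in every constant depth, and Amano~\cite{amano} raised the exponent to nearly $k$ for hypergraphs. For proofs, there are bounds of the form $n^{\Theta(k)}$ for resolution by Atserias, Lauria, and Nordstr\"om~\cite{aln}, and quasipolynomial bounds for DNF-resolution by Atserias, M\"uller, and Oliva~\cite{amo}. We know of no counterpart of Rossman's theorem for bounded-depth Frege. Scaling down the standard hard formulas cannot provide one. They have polynomial-size Frege refutations, hence depth-$d$ refutations of size $2^{n^{O(1/d)}}$~\cite{fps}, so that their complexity keeps falling superpolynomially as $d$ grows.

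We prove that bounded-depth Frege does have feasible interpolation, with bounded-depth interpolants, for a natural class of formulas. A \emph{chain formula} says that a state $a_0$ is joined to a state $a_1$ by $L$ consecutive links, each checked by a CNF. The obvious way to refute it is induction on an invariant of the states. Suppose that $a_0$ and $a_1$ belong to two classes, in each of which any two states can be linked, as happens for random self-reducible problems. We show that if $L$ is at least a suitable power of $\log S$, then \emph{every} refutation of size $S$ and constant depth $d$ yields a circuit that distinguishes random chains from the two classes (Theorem~\ref{thm:int}). The circuit has depth $d+O(1)$ and size $S(\log S)^{O(1)}$.

Because so little is lost in size, the theorem transfers sharp circuit lower bounds. We apply it to the principle that row operations and column shifts cannot destroy a sparse linear dependence among the columns of a matrix. The outcome is that every growth rate $S$ between $N$ and $2^{N^{o(1)}}$ is, up to a factor $S^{o(1)}$, the refutation size of a family of $4$-CNFs in DNF-resolution and in all sufficiently large constant depths at once (Theorem~\ref{thm:hier}). Extending the range to $2^{N^\ep}$ would give superpolynomial lower bounds for unrestricted Frege systems~\cite{fps}.

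The interpolation argument is short, and the only outside result it uses is the ordinary switching lemma. Given a chain of unknown type, we splice it between a chain that starts at $a_0$ and a chain that ends at $a_1$. We assign truth values to the formulas of the refutation in a way that overlooks the two seams, in the spirit of forcing and of the evaluations of~\cite{ajtai,kpw}. Since the refutation is correct, what we see at its first false line must change when we move one seam or the other. On the other hand, a seam between two chains of the same type can usually be moved unnoticed. The interpolant tests which seam matters.

Section~\ref{sec:prelim} fixes notation and records a consequence of the switching lemma. Chain formulas are introduced in Section~\ref{sec:chains}, and the interpolation theorem is proved in Section~\ref{sec:int}. Section~\ref{sec:sep} contains the size hierarchy and its reading in bounded arithmetic (Theorem~\ref{thm:arith}). Section~\ref{sec:concl} lists some open problems.

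\section{Notation and preliminaries}\label{sec:prelim}

Logarithms are binary, and $[k]=\{1,\dots,k\}$. For background in proof complexity and bounded arithmetic, see~\cite{book}.

Formulas and circuits are built from inputs and the constant $\bot$ using $\neg$ and binary~$\lor$. A conjunction of any length abbreviates $\neg\bigvee\neg$. The \emph{size} of a circuit is its number of nodes. The \emph{disjuncts} of a disjunction are the nodes, other than disjunctions, that we reach from it by descending through disjunctions only. Inputs and $\bot$ have \emph{depth}~$0$, negation does not change depth, and the depth of a disjunction is one more than the largest depth of its disjuncts. The depth of a circuit is the largest depth of a node. This is the usual depth for unbounded fan-in gates.

We fix a Frege system in this language, that is, a finite, sound, and implicationally complete set of schematic rules. A \emph{refutation} of a CNF is a derivation of $\bot$ from its clauses. Its depth is the largest depth of a line, and its size is the number of distinct subformulas of its lines. Our upper bounds hold even for the number of symbols.

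The system $\mathrm{Res}(k)$ of~\cite{kra:wphp} operates with $k$-DNFs, using axioms $p\lor\neg p$, weakening, introduction of conjunctions, and cuts on terms. With no bound on~$k$, it is called \emph{DNF-resolution}. Each of its steps can be simulated by a Frege derivation of a constant depth~$d_0$, and of size polynomial in the size of the lines involved.

We use the switching lemma in the following form; see~\cite[\S4.4]{od}.

\begin{Thm}[H\aa stad~\cite{has:sw}]\label{thm:sw}
Let $f$ be an $s$-DNF. Leave each variable free with probability $1/(10s)$, and otherwise set it to a uniform bit, independently. With probability at least $1-2^{-s}$, the restricted function has a decision tree of depth at most~$s$.\qed
\end{Thm}

Let $\Omega$ be a finite probability space. We also consider circuits on $\Omega^m$, whose input nodes are labelled by arbitrary Boolean functions on $\Omega^m$. Such a circuit is \emph{local} if each input node depends on at most two coordinates. Let $\omega,\omega'\in\Omega^m$ be independent samples from the product distribution, and let $\omega^K$ agree with $\omega'$ on $K$ and with $\omega$ elsewhere. For $f\colon\Omega^m\to\{0,1\}$ and $J\subseteq[m]$, define the random variable
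\[\partial_Jf=\bigoplus_{K\subseteq J}f(\omega^K).\]
The case $r=1$ of the next lemma is a weak form of the bound on average sensitivity from~\cite{lmn,bop}.

\begin{Lem}\label{lem:sens}
Let $f\colon\Omega^m\to\{0,1\}$ have a local circuit of size at most $S$ and depth at most~$D$. If $r\ge1$, and $s\ge\max\{2,\log S+r\log m\}$ is an integer, then
\[\sum_{|J|=r}\Pr[\partial_Jf=1]\le(10s)^{(D+1)r}.\]
\end{Lem}
\begin{proof}
Take independent $\beta^0,\beta^1\in\Omega^m$. For $u\in\F_2^m$, put $\beta^u=(\beta^{u_1}_1,\dots,\beta^{u_m}_m)$ and $g(u)=f(\beta^u)$. If $u$ is uniform and $\bar u$ is its complement, then $(\beta^u,\beta^{\bar u})$ is distributed as $(\omega,\omega')$. In these terms, $\partial_Jf$ is the coefficient of $\prod_{i\in J}v_i$ in the multilinear polynomial $v\mapsto g(u+v)$ over~$\F_2$. Fix $\beta^0$ and $\beta^1$. It suffices to bound the expected number $W$ of monomials of degree~$r$ in this polynomial.

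Put each index in a set $K$ with probability $p=(10s)^{-D}$, and set $v_i=0$ for $i\notin K$. The expected number of surviving monomials of degree $r$ is $p^rW$. The effect on $g$ is that of $D$ successive restrictions as in Theorem~\ref{thm:sw}. Input nodes have decision trees of depth at most $2\le s$, and a disjunction of trees of depth $s$ is an $s$-DNF. Hence, except with probability $S2^{-s}\le m^{-r}$, for every $j\le D$ all nodes of depth at most $j$ have trees of depth at most $s$ after $j$ restrictions.

A tree of depth $s$ has at most $2^r\binom sr\le(2s)^r$ monomials of degree $r$. This follows by induction from the identity $T=T_0+v_i(T_0+T_1)$, where $T_0,T_1$ are the subtrees at the root. In the exceptional case there are at most $m^r$ such monomials. Thus $p^rW\le(2s)^r+1\le(10s)^r$.
\end{proof}

\section{Chain formulas}\label{sec:chains}

\begin{Def}
Let $\Lambda(x,w,x')$ be a CNF, where $x,x'$ are tuples of $p$ variables, and $w$ is another tuple of variables. We call elements of $\{0,1\}^p$ \emph{states}. For states $a_0,a_1$, the \emph{chain formula} $\Ch_L(\Lambda,a_0,a_1)$ is the CNF
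\[x^0=a_0\ \land\ \bigwedge_{t=1}^L\Lambda(x^{t-1},w^t,x^t)\ \land\ x^L=a_1,\]
where the two equations are written as unit clauses. Its \emph{$t$th link} is $\Lambda(x^{t-1},w^t,x^t)$. Its $t$th \emph{block} of variables consists of $w^t$ and $x^t$, and block $0$ consists of $x^0$. A \emph{chain} is an assignment that satisfies all the links.
\end{Def}

\begin{Def}
A \emph{source} $\src$ for $\Lambda$ consists of a finite probability space $\Omega$ of \emph{seeds}, a state $x(\omega)$ for each seed, and a string $w(\omega,\omega')$ for each pair of seeds, such that
\[\Lambda\bigl(x(\omega),w(\omega,\omega'),x(\omega')\bigr)\qquad\text{for all }\omega,\omega'\in\Omega.\]
It \emph{contains} the states $x(\omega)$. A sequence of seeds $\omega_0,\dots,\omega_L$ determines the chain with $x^t=x(\omega_t)$ and $w^t=w(\omega_{t-1},\omega_t)$. If the seeds are drawn independently, we obtain the \emph{random chain}~$\src^L$.
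\end{Def}

Our sources will be orbits of groups. Call a permutation $\gamma$ of $\{0,1\}^p$ \emph{elementary} if each bit of $\gamma^uy$ is a function of $u\in\{0,1\}$ and of at most two bits of~$y$.

\begin{Def}\label{def:group}
A \emph{program} for a permutation group $G$ on $\{0,1\}^p$ is a sequence $\Gamma=(\gamma_1,\dots,\gamma_q)$ of elementary members of $G$ such that every $g\in G$ equals $\gamma_q^{u_q}\cdots\gamma_1^{u_1}$ for some $u\in\{0,1\}^q$. The $4$-CNF $\Lambda_\Gamma(x,w,x')$ expresses, bit by bit, the equations
\[y^j=\gamma_j^{u_j}y^{j-1},\qquad j=1,\dots,q.\]
Here $y^0$ is $x$, $y^q$ is $x'$, and $w$ consists of the \emph{control bits} $u_1,\dots,u_q$ and the states $y^1,\dots,y^{q-1}$.
\end{Def}

Every state $a$ is contained in a source for $\Lambda_\Gamma$, the \emph{orbit source} of~$a$. Its seeds are uniform elements $g\in G$, and $x(g)=ga$. The control bits of $w(g,g')$ are a fixed representation of $g'g^{-1}$, and the intermediate states are computed from them and from~$ga$.

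\section{Interpolation}\label{sec:int}

\begin{Thm}\label{thm:int}
There is a constant $c$, depending only on the Frege system, with the following property. Let $\src_0$ and $\src_1$ be sources for $\Lambda$ that contain $a_0$ and $a_1$, respectively. Let $S\ge c$, $1\le d\le\log S$, and $L\ge(\log S)^{cd^2}$. If $\Ch_L(\Lambda,a_0,a_1)$ has a refutation of size at most $S$ and depth at most $d$, then there is a circuit $C$ of size at most $S(\log S)^{cd^2}$ and depth at most $d+c$ such that
\[\Pr[C(\src_0^L)=1]-\Pr[C(\src_1^L)=1]\ge0.9.\]
\end{Thm}

Fix such a refutation $\pi_1,\pi_2,\dots,\bot$ without repeated lines. It has at most $S$ lines. A \emph{subformula} will mean a subformula of one of them. Put
\[\lambda=\lceil\log S\rceil,\qquad b=\lambda^{c_1d},\qquad h=2b^d,\qquad m=bh^2,\]
where the integer constant $c_1$ will be chosen in Claim~\ref{cl:avg}. We choose $c$ last, so we may assume that $S$ is large and that $2m<L$. As $d\le\lambda$, for any fixed $c_1$ we have
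\begin{equation}\label{eq:small}
\log(Sm)=o(\lambda^3)\qquad\text{as }S\to\infty.
\end{equation}

Let $U=\{1,\dots,m\}$ and $V=\{m+1,\dots,2m\}$. For $0\le j\le d$, we cut $U$ and $V$ into consecutive intervals of length $2b^j$, called \emph{$j$-intervals}. A \emph{$j$-cell} is the product of a $j$-interval in $U$ and a $j$-interval in~$V$. We write $\sim_j$ for the relation of lying in the same $j$-interval, or in the same $j$-cell. The larger of the two elements of the $0$-interval that contains $\sigma$ is denoted~$\sigma^+$.

Let $X,Y,Z$ be chains such that $X$ starts with $a_0$, and $Z$ ends with $a_1$. For $(\sigma,\tau)\in U\times V$, let $H(\sigma,\tau)$ be the assignment that takes the blocks $t<\sigma$ from $X$, the blocks $\sigma\le t<\tau$ from $Y$, and the blocks $t\ge\tau$ from~$Z$. It satisfies all clauses of the chain formula outside the links $\sigma$ and~$\tau$.

\begin{Def}\label{def:val}
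For a subformula $\fii$ and a point $P=(\sigma,\tau)\in U\times V$, we define a bit $[\fii](P)$. If $\fii$ is a variable, it is its value under $H(\sigma^+,\tau^+)$. We put $[\bot]=0$ and $[\neg\fii]=1-[\fii]$. If $\fii=\psi_0\lor\psi_1$ has depth $j$, then
\begin{equation}\label{eq:bin}
[\fii](P)=\bigvee_{P'\sim_jP}\bigl([\psi_0](P')\lor[\psi_1](P')\bigr).
\end{equation}
\end{Def}

Since the cells are nested, unwinding \eqref{eq:bin} gives
\begin{equation}\label{eq:flat}
[\fii](P)=\bigvee_\chi\ \bigvee_{P'\sim_jP}[\chi](P'),
\end{equation}
where $\chi$ runs over the disjuncts of $\fii$. These values need not respect disjunction pointwise. We watch for a failure at the first false line, much as in the game of Pudl\'ak and Buss~\cite{pb}.

\begin{Def}
If $\pi_i$ is a clause of the chain formula, its only \emph{active formula} is $\pi_i$. Otherwise, fix a rule and a substitution by which $\pi_i$ is inferred. Its active formulas are then the images of all subformulas of the premises and the conclusion of the schematic rule. There are $O(1)$ of them.

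Let $v$ be any labelling of subformulas by bits with $v(\bot)=0$. Its \emph{transcript} consists of the least $i$ such that $v(\pi_i)=0$, and of the labels of the active formulas of~$\pi_i$. We write $\tr(P)$ for the transcript of $\fii\mapsto[\fii](P)$.
\end{Def}

The transcript has $O(\log S)$ bits. It is computed from $v$ by a circuit of constant depth and size $O(S\log S)$, because the disjunctions $\neg v(\pi_1)\lor\dots\lor\neg v(\pi_i)$ can share their nodes.

\begin{Lem}\label{lem:moves}
The function $\tr$ is not constant on any $d$-cell.
\end{Lem}
\begin{proof}
Assume that it is constant on a $d$-cell $Q$, and that it names the line $\pi_i$. If $\pi_i$ is a clause of the chain formula, choose $P=(\sigma,\tau)\in Q$ so that the clause lies outside the links $\sigma^+$ and~$\tau^+$. Then one of its literals has value $1$ at $P$. Hence $[\pi_i](P)=1$, a contradiction.

Otherwise, $\pi_i$ is inferred by a rule. The values of its active formulas are constant on $Q$, so by \eqref{eq:bin} they respect all connectives displayed in the rule. The premises are earlier lines, and have value $1$, whereas the conclusion has value~$0$. This contradicts the soundness of the rule.
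\end{proof}

Call a $d$-cell $I\times J$ \emph{$U$-stable} if for every $\tau\in J$, the function $\tr(\cdot,\tau)$ is constant on $I$. Define \emph{$V$-stable} cells symmetrically. By Lemma~\ref{lem:moves}, no cell is both. We will show that the type of $Y$ decides which of the two properties a typical cell has.

We need a tail bound for events that depend on the past of one random sequence and on the future of another.

\begin{Lem}\label{lem:tail}
Let $\xi,\eta\in\Omega^U$ be independent samples from the product distribution, and let $R_1<\dots<R_B$ be disjoint intervals in~$U$. For each $i$, let $E_i$ be an event such that
\begin{enumerate}
\item $E_i$ depends only on $\xi_t$ for $t\le\max R_i$, and on $\eta_t$ for $t\ge\min R_i$;
\item given any values of $\xi_t,\eta_t$ for $t\notin R_i$, the probability of $E_i$ is at most $2^{-8}$.
\end{enumerate}
Then $\Pr[E_1\cap\dots\cap E_B]\le2^{-B}$.
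\end{Lem}
\begin{proof}
Let $p_i$ be the probability of $E_i$ conditional on everything except $(\xi_t)_{t\in R_i}$. It is a function of $\xi_t$ for $t<\min R_i$, and of $\eta_t$ for $t\ge\min R_i$. Let $F_i$ be the event $p_i>2^{-4}$, and let $G_i=E_i\setminus F_i$.

Fix $\eta$, and reveal $\xi$ from left to right. When we arrive at $R_i$, the events $G_1,\dots,G_{i-1}$ are decided, and $G_i$ has conditional probability at most $2^{-4}$. Thus $\Pr[\bigcap_{i\in K}G_i]\le2^{-4|K|}$ for all $K\subseteq[B]$.

Next, fix $\xi$, and reveal $\eta$ from right to left. When we arrive at $R_i$, the events $F_{i+1},\dots,F_B$ are decided. The conditional expectation of $p_i$ is at most $2^{-8}$ by (i) and (ii), so $F_i$ has conditional probability at most $2^{-4}$ by Markov's inequality. Thus $\Pr[\bigcap_{i\in K}F_i]\le2^{-4|K|}$ as well.

If all $E_i$ hold, there is a set $K$ such that $G_i$ holds for $i\in K$, and $F_i$ holds for $i\notin K$. Either $K$ or its complement has at least $B/2$ elements. The total probability is therefore at most $2^B2^{-2B}$.
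\end{proof}

From now on, let $X$ be the random chain $\src_0^L$ with its seed number $0$ replaced by a fixed seed whose state is~$a_0$. Let $Z$ be $\src_1^L$ with its seed number $L$ replaced by a fixed seed whose state is~$a_1$. Let $Q$ be a uniformly random $d$-cell. We take $X,Y,Z,Q$ to be independent.

\begin{Prop}\label{prop:stable}
If $Y$ is distributed as $\src_0^L$, then $Q$ is $U$-stable with probability at least $0.95$. If $Y$ is distributed as $\src_1^L$, then $Q$ is $V$-stable with probability at least $0.95$.
\end{Prop}
\begin{proof}
We start with the first assertion. Let $\Omega$ be the seed space of $\src_0$, and let $\xi_t$ and $\eta_t$ be the seeds of $X$ and $Y$. Fix $Z$, and fix $\xi_t,\eta_t$ for $t\notin U$.

As $X$ and $Y$ come from the same source, the seam between them can be repaired. For $\omega\in\Omega^U$ and $\tau\in V$, consider the chain with seeds
\[\xi_0,\ \omega_1,\dots,\omega_m,\ \eta_{m+1},\dots,\eta_L.\]
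Let $\hat H(\omega,\tau)$ take the blocks $t<\tau$ from this chain, and the other blocks from~$Z$. For $\sigma\in U$, put
\[\omega(\sigma)=(\xi_1,\dots,\xi_{\sigma-1},\eta_\sigma,\dots,\eta_m).\]
Then $\hat H(\omega(\sigma),\tau)$ differs from $H(\sigma,\tau)$ only in $w^\sigma$.

Define bits $\hv\fii(\omega,\tau)$ as in Definition~\ref{def:val}, but moving only the second coordinate. That is, a variable gets its value under $\hat H(\omega,\tau^+)$, we treat $\bot$ and $\neg$ as before, and for a disjunction $\fii$ of depth $j$ we put
\[\hv\fii(\omega,\tau)=\bigvee_\chi\ \bigvee_{\tau'\sim_j\tau}\hv\chi(\omega,\tau'),\]
where $\chi$ runs over the disjuncts of~$\fii$. Let $\first_{\fii,\tau}(\omega)$ be the first pair $(\chi,\tau')$, in some fixed order, that makes this disjunction true, or a special symbol if there is none. Let $\widehat\tr_\tau(\omega)$ be the transcript of $\fii\mapsto\hv\fii(\omega,\tau)$.

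We call the functions $\first_{\fii,\tau}$ and $\widehat\tr_\tau$ on $\Omega^U$ \emph{tests}. They do not depend on $\xi_t,\eta_t$ for $t\in U$. A \emph{jump} of a test $f$ in an interval $R\subseteq U$ is a number $\sigma$ such that $\sigma,\sigma+1\in R$ and $f(\omega(\sigma))\ne f(\omega(\sigma+1))$.

\begin{Cl}\label{cl:avg}
For a suitable $c_1$, the following holds for every test $f$ and every interval $R\subseteq U$. Given any values of $\xi_t,\eta_t$ for $t\notin R$, the expected number of jumps of $f$ in $R$ is at most $b/\lambda^4$.
\end{Cl}
\begin{proof}
Each bit of $\hat H(\omega,\tau)$ depends on at most two coordinates of $\omega$. Hence $f$ has a local circuit of depth $d+O(1)$ and size $(Sm)^{O(1)}$, with $O(\log(Sm))$ outputs. The implied constants depend only on the Frege system.

For $\sigma\in R$, the coordinates of $\omega(\sigma)$ outside $R$ are fixed, and do not depend on~$\sigma$. We substitute them into the circuit. The remaining coordinates have the product distribution, and $\omega(\sigma+1)$ arises from $\omega(\sigma)$ by resampling coordinate~$\sigma$. By \eqref{eq:small}, we can apply Lemma~\ref{lem:sens} to each output with $r=1$ and $s=\lambda^3$. The expected number of jumps is thus at most $\lambda^3(10\lambda^3)^{d+O(1)}\le\lambda^{c_0d}$, for an integer $c_0$ that does not depend on~$c_1$. Take $c_1=c_0+4$.
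\end{proof}

\begin{Cl}\label{cl:quiet}
With probability at least $0.99$, the following holds. For every disjunction $\fii$, say of depth $j$, every $\tau\in V$, and every $j$-interval $I\subseteq U$, there is a $(j-1)$-interval $I'\subseteq I$ in which $\first_{\fii,\tau}$ has no jump.
\end{Cl}
\begin{proof}
Fix $\fii,\tau,I$. Split $I$ into $B=\lambda^3$ intervals $R_i$, each made of $b/\lambda^3$ consecutive $(j-1)$-intervals. Let $E_i$ be the event that $\first_{\fii,\tau}$ has a jump in every $(j-1)$-interval of~$R_i$. It satisfies condition (i) of Lemma~\ref{lem:tail}, as it depends only on $\omega(\sigma)$ for $\sigma\in R_i$. By Claim~\ref{cl:avg} and Markov's inequality, the probability in condition (ii) is at most $1/\lambda\le2^{-8}$. So all $E_i$ hold with probability at most $2^{-\lambda^3}$. There are at most $Sm^2$ triples $(\fii,\tau,I)$, and the claim follows from~\eqref{eq:small}.
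\end{proof}

\begin{Cl}\label{cl:agree}
Assume that the event of Claim~\ref{cl:quiet} occurs. Let $\fii$ be a subformula of depth at most~$j\le d$, let $I\subseteq U$ be a $j$-interval, and let $\tau\in V$. If $\hv\fii(\omega(\sigma),\tau)=v$ for all $\sigma\in I$, then $[\fii](\sigma,\tau)=v$ for all $\sigma\in I$.
\end{Cl}
\begin{proof}
We use induction on $\fii$. By subdividing $I$, we may assume that $\fii$ has depth exactly~$j$. The cases of $\bot$ and negation are immediate.

Let $\fii$ be a variable, and $I=\{\sigma,\sigma+1\}$. On $I$, the value $[\fii](\cdot,\tau)$ is given by $H(\sigma+1,\tau^+)$. If $\fii$ does not belong to $w^{\sigma+1}$, it has the same value under $\hat H(\omega(\sigma+1),\tau^+)$. If it does, its value is taken from $Y$, and it has the same value under $\hat H(\omega(\sigma),\tau^+)$. Either way, the value is~$v$.

Let $\fii$ be a disjunction. If $v=0$, then $\hv\chi(\omega(\sigma),\tau')=0$ for all disjuncts $\chi$, all $\tau'\sim_j\tau$, and all $\sigma\in I$. By the induction hypothesis, all terms on the right of \eqref{eq:flat} vanish. If $v=1$, take $I'\subseteq I$ as in Claim~\ref{cl:quiet}. There is then a single pair $(\chi,\tau')$ such that $\hv\chi(\omega(\sigma),\tau')=1$ for all $\sigma\in I'$. Since $\chi$ has depth at most $j-1$, the induction hypothesis gives $[\chi](\sigma,\tau')=1$ for $\sigma\in I'$. By \eqref{eq:flat}, we have $[\fii](\sigma,\tau)=1$ for all $\sigma\in I$.
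\end{proof}

Now write $Q=I\times J$. There are $bh$ choices for $I$, and $|J|=h$. By Claim~\ref{cl:avg} with $R=U$, the probability that some $\widehat\tr_\tau$ with $\tau\in J$ has a jump in $I$ is at most
\[h\cdot\frac{b/\lambda^4}{bh}=\lambda^{-4}\le0.01.\]
Assume that there is no such jump, and that the event of Claim~\ref{cl:quiet} occurs. Let $\tau\in J$. The transcript $\widehat\tr_\tau(\omega(\sigma))$ is the same for all $\sigma\in I$; say it names the line~$\pi_i$. Then $\hv\fii(\omega(\sigma),\tau)$ is constant on $I$ whenever $\fii$ is one of $\pi_1,\dots,\pi_i$, or an active formula of~$\pi_i$. By Claim~\ref{cl:agree}, $[\fii](\sigma,\tau)$ has the same constant value for these formulas. Hence $\tr(\sigma,\tau)=\widehat\tr_\tau(\omega(\sigma))$ on $I$, and $Q$ is $U$-stable.

The second assertion has the same proof, with the two coordinates exchanged. Now $\xi_t$ and $\eta_t$ are the seeds of $Y$ and $Z$, and we fix $X$ and the seeds outside~$V$. The repaired assignment takes the blocks $t<\sigma$ from $X$, and the other blocks from the chain with seeds $\xi_0,\dots,\xi_{\tau-1},\eta_\tau,\dots,\eta_L$. It differs from $H(\sigma,\tau)$ only in $w^\tau$. As $2m<L$, the seeds with indices in $V$ are independent samples from the seed space of $\src_1$.
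\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
Given $X,Z,Q$, let $C(Y)=1$ iff $Q$ is $U$-stable. By Proposition~\ref{prop:stable} and Lemma~\ref{lem:moves}, $C$ accepts $\src_0^L$ with probability at least $0.95$, and $\src_1^L$ with probability at most $0.05$. Fix $X,Z,Q$ so that the difference remains at least~$0.9$.

If $\fii$ is a variable, $[\fii](P)$ is now a constant or a bit of $Y$. By \eqref{eq:bin}, all values $[\fii](P)$ for $P\in Q$ are computed by a circuit of size $O(Sh^4)$. Its disjunctions unwind as in \eqref{eq:flat}, so its depth is at most~$d$. Computing and comparing the $h^2$ transcripts adds $O(h^2S\log S)$ nodes and constant depth. As $h$ and $m$ are $(\log S)^{O(d^2)}$, a large enough $c$ meets all requirements.
\end{proof}

The repaired links occur only in the analysis. This is essential, since $C$ does not know the type of its input, and a link between states of different types need not exist.

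For orbit sources, the interpolant needs just one state.

\begin{Cor}\label{cor:group}
Let $\Gamma$ be a program for $G$, and let $c,S,d,L$ be as in Theorem~\ref{thm:int}. Suppose that $\Ch_L(\Lambda_\Gamma,a_0,a_1)$ has a refutation of size at most $S$ and depth at most $d$. Then there is a circuit $C(x)$ of size at most $S(\log S)^{cd^2}$ and depth at most $d+c$, each input node of which is a constant or a bit of $gx$ for some $g\in G$, such that
\[\Pr_{x\in Ga_0}[C(x)=1]-\Pr_{x\in Ga_1}[C(x)=1]\ge0.9\]
for the uniform distributions on the two orbits.
\end{Cor}
\begin{proof}
Apply the theorem to the orbit sources of $a_0$ and $a_1$. Generate the seeds as $g_0g,\dots,g_Lg$, where $g_0,\dots,g_L,g$ are independent and uniform. Fix $g_0,\dots,g_L$ so that the difference of the probabilities remains at least $0.9$. The control bits become constants, the same for both sources. Every state in the chain, including the intermediate ones, is the image of $x=ga_i$ under a fixed element of~$G$.
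\end{proof}

\begin{Exm}\label{exm:parity}
Let $\gamma_j$ flip the bits $j$ and $j+1$ of a state in $\{0,1\}^n$, for $1\le j<n$. The two orbits are the even and the odd strings. If $a_0$ is even and $a_1$ is odd, the chain formula is a Tseitin contradiction on a grid-like graph. The inputs in Corollary~\ref{cor:group} are literals, and $C$ agrees with the indicator of even strings on $95\%$ of all strings. Its average sensitivity is therefore $\Omega(n)$. For $L=n$ and constant $d$, Lemma~\ref{lem:sens} shows that refutations have size $2^{n^{\Omega(1)}}$. This recovers a known exponential lower bound (cf.~\cite{has:grid}) from the ordinary switching lemma.

For $L=1$, the same formula is refuted by unit propagation. Some lower bound on $L$ is thus necessary in Theorem~\ref{thm:int}.
\end{Exm}

\section{Separations}\label{sec:sep}

To obtain a size hierarchy, we need two orbits that are distinguished by exhaustive search through $n^k$ candidates, and not by any substantially smaller bounded-depth circuit.

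\subsection{Sparse dependences}

Let $3\le k\le n$. Let $E=(E_1,\dots,E_k)$ be subsets of $[k]$ such that $e\in E_e$ and $|E_e|\le\ell$ for all~$e$. Put
\[E(I)=\bigcup_{e\in I}E_e,\qquad\kappa=\min\bigl\{|E(I)|:|I|\ge k/2\bigr\}.\]
Always $k/2\le\kappa\le k$. The reader may keep in mind the case $E_e=\{e\}$; larger sets only serve to bring $\kappa$ close to~$k$.

Our states are matrices over $\F_2$. Their columns are indexed by the pairs $(e,x)$ with $e\in[k]$ and $x\in\Z_n^{E_e}$. There are $M\le kn^\ell$ columns, and we take $2M$ rows. A vector $z\in\Z_n^k$ selects the $k$ columns $z[e]=(e,z{\restriction}E_e)$, and we write
\[Az=\sum_{e=1}^kA_{z[e]}.\]

Let $G$ be generated by the \emph{row operations}, which add one row to another, and the \emph{shifts}. The shift by $s\in\Z_n^k$ moves each column $(e,x)$ to position $(e,x+s{\restriction}E_e)$. Row operations commute with shifts, and both are elementary. By Gaussian elimination, every invertible transformation of the rows is a product of at most $(2M)^2$ row operations. We obtain a program $\Gamma$ for $G$ by writing down the list of all row operations $(2M)^2$ times, followed by $n$ copies of the shift by each unit vector.

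Let $a_1$ be the identity matrix with $M$ zero rows appended. Let $a_0$ be obtained from $a_1$ by replacing the column $\vec0[1]$ with the sum of the columns $\vec0[2],\dots,\vec0[k]$. Matrices with the same kernel are row equivalent. Hence $Ga_1$ consists of the matrices with linearly independent columns. The orbit $Ga_0$ consists of the matrices whose columns satisfy exactly one nontrivial linear relation, where this relation has the form $Az=0$.

\begin{Def}
$\Dep_{n,E}$ is the $4$-CNF $\Ch_n(\Lambda_\Gamma,a_0,a_1)$. It has size $n^{O(\ell)}$.
\end{Def}

\begin{Prop}\label{prop:upper}
$\Dep_{n,E}$ has a $\mathrm{Res}(k)$ refutation, and a Frege refutation of depth $d_0$, of size $2^{O(k)}n^{k+O(\ell)}$.
\end{Prop}
\begin{proof}
List all matrices of variables in the formula, including the intermediate ones, as $A^0,\dots,A^T$, where $T=n^{O(\ell)}$. Let $P_{j,z,r}$ be the $k$-DNF with $2^{k-1}$ terms saying that the $r$th entry of $A^jz$ is~$1$. Then $D_{j,z}=\bigvee_rP_{j,z,r}$ says that $A^jz\ne0$. We derive $D_{j,z}$ for all $z$, for $j=T,\dots,0$ in turn. For $j=T$, one of its terms follows from the unit clauses $A^T=a_1$.

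Fix $z$, and let $u$ be the control bit of the step from $A^{j-1}$ to $A^j$. For each $i\in\{0,1\}$ there is a vector $z_i$, equal to $z$ or to its shift, with the following property: if $u=i$, each entry of $A^jz_i$ equals an entry of $A^{j-1}z$, or the sum of two of them. So for each term $\theta$ of $D_{j,z_i}$, there are rows $r,r'$ such that the $k$-DNF
\[u\ne i\ \lor\ \neg\theta\ \lor\ P_{j-1,z,r}\ \lor\ P_{j-1,z,r'}\]
follows from clauses of $\Dep_{n,E}$ in $O(k)$ variables. It has a derivation of size $2^{O(k)}$ by case analysis. Cutting the terms of $D_{j,z_i}$ one by one, we obtain $u\ne i\lor D_{j-1,z}$. A cut on $u$ gives $D_{j-1,z}$.

Finally, each term of $D_{0,\vec0}$ contradicts one of the unit clauses $A^0=a_0$. The refutation has $2^{O(k)}n^{k+O(\ell)}$ lines, each of size $2^{O(k)}n^{O(\ell)}$, which gives both bounds.
\end{proof}

The circuit lower bound follows Rossman's method~\cite{ros}, and the sets $E_e$ play the role of Amano's hyperedges~\cite{amano}. For $E_e=\{e\}$, the problem is a version of planted $k$-XOR. An average-case lower bound for planted $k$-XOR, by an argument of the same kind as below, appears in~\cite{xor}; see~\cite{lin,chu} for related bounds with growing~$k$. We claim no novelty for the method. We give a proof because we need a sharp exponent, and inputs that are functions of whole columns.

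\begin{Prop}\label{prop:circ}
Let $C$ be a circuit of size at most $S$ and depth at most $D$, each input node of which is a function of one column of a matrix. Put $\mu=\bigl(10\lceil\log S+k\log M\rceil\bigr)^{D+1}$. Then
\[\Pr_{A\in Ga_0}[C(A)=1]-\Pr_{A\in Ga_1}[C(A)=1]\le S(2\mu)^kn^{-\kappa}+\bigl((1+\mu/n)^k-1\bigr)+2^{1-M}.\]
\end{Prop}
\begin{proof}
Choose independently a uniform matrix $A$, a uniform $z\in\Z_n^k$, and a uniform tuple of column vectors $v_1,\dots,v_k$ with sum~$0$. For $y\in\{0,1\}^k$, let $A(y)$ be $A$ with column $z[e]$ replaced by $v_e$ for each $e$ such that $y_e=1$.

The distributions of $A(\vec0)$ and $A(\vec1)$ are $G$-invariant. At most $M$ uniform vectors in $\F_2^{2M}$ are linearly independent except with probability $2^{-M}$. We apply this to the columns of $A(\vec0)$, and to the columns of $A(\vec1)$ other than $z[1]$. It follows that the two distributions are within statistical distance $2^{-M}$ of the uniform distributions on $Ga_1$ and $Ga_0$, respectively. It remains to bound the probability that $C(A(y))$ depends on~$y$.

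For a node $g$ of $C$, write $g(A(y))=\sum_Ig_I\prod_{e\in I}y_e$ over~$\F_2$. Let $\emptyset\ne I\subsetneq[k]$. The coefficient $g_I$ depends only on $A$, $z$, and $(v_e)_{e\in I}$. These vectors $v_e$ are independent and uniform, so we may take them to be the columns $A'_{z[e]}$ of a second uniform matrix~$A'$. Then $g_I=\partial_Jg$ for $J=\{z[e]:e\in I\}$, where the coordinates are the columns. The set $J$ is independent of $A$ and $A'$, and it takes each value with probability at most $n^{-|E(I)|}$. By Lemma~\ref{lem:sens},
\begin{equation}\label{eq:coef}
\Pr[g_I=1]\le\mu^{|I|}n^{-|E(I)|}.
\end{equation}

Except with probability $S(2\mu)^kn^{-\kappa}$, we therefore have $g_I=0$ for all nodes $g$ and all $I$ with $k/2\le|I|<k$. In that case every node has degree less than $k/2$ in $y$, by induction. Indeed, input nodes have degree at most $1<k/2$. A negation or a binary disjunction of polynomials of degree less than $k/2$ has degree less than $k$, hence less than $k/2$.

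In particular, the coefficient of $y_1\cdots y_k$ at the output node vanishes. By \eqref{eq:coef} and $|E(I)|\ge|I|$, the other nonconstant coefficients at the output node all vanish except with probability $\sum_{I\ne\emptyset}(\mu/n)^{|I|}=(1+\mu/n)^k-1$.
\end{proof}

\subsection{The size hierarchy}

\begin{Thm}\label{thm:lower}
For every $\ell$ and every $0<\ep\le1/4$, there is $\delta>0$ such that the following holds for all sufficiently large~$n$. If $k$ and $E$ are as above, $d\ge1$, and $(k\log n)^{d^2}\le n^\delta$, then every depth-$d$ refutation of $\Dep_{n,E}$ has size greater than $n^{\kappa-\ep k}$.
\end{Thm}
\begin{proof}
Assume there is a refutation of size at most $S=n^{\kappa-\ep k}$. We have $\frac k4\log n\le\log S\le k\log n$. If $\delta\le1/c$ and $n$ is large, then $S\ge c$, $d\le\log S$, and $(\log S)^{cd^2}\le n^{c\delta}\le n$. Thus Corollary~\ref{cor:group} applies. It gives a circuit of size at most $Sn^{c\delta}$ and depth at most $d+c$ whose acceptance probabilities on the two orbits differ by at least $0.9$. For $g\in G$, every bit of $gA$ is a function of one column of $A$, so we can use Proposition~\ref{prop:circ}. For large $n$, its parameter satisfies
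\[\mu\le(k\log n)^{2(d+c+1)}\le n^{2(c+2)\delta},\]
and we obtain
\[0.9\le n^{c\delta-\ep k}(2\mu)^k+\bigl(e^{k\mu/n}-1\bigr)+2^{1-M}.\]
If $\delta$ is small enough, the right-hand side tends to $0$ as $n\to\infty$, uniformly in $k\le n^\delta$. This is a contradiction.
\end{proof}

For $k=(\log n)^{O(1)}$, the theorem covers depths up to a constant multiple of $\sqrt{\log n/\log\log n}$.

\begin{Thm}\label{thm:hier}
Let $S$ be a function such that $N\le S(N)\le2^{N^{o(1)}}$. There are $4$-CNFs $F_N$ of size $\Theta(N)$ with the following properties.
\begin{enumerate}
\item $F_N$ has a DNF-resolution refutation, and a Frege refutation of depth $d_0$, of size at most $S(N)^{1+o(1)}$.
\item For every constant $d$, all depth-$d$ Frege refutations of $F_N$ have size at least $S(N)^{1-o(1)}$.
\end{enumerate}
\end{Thm}
\begin{proof}
First fix $0<\ep\le1/4$, and put $\ell=1+\lceil3/\ep\rceil$. For every $k$, we can choose $E$ so that $\kappa\ge(1-\ep)k$. Indeed, let $E_e$ consist of $e$ and $\ell-1$ independent uniform elements of~$[k]$. For given $I,W\subseteq[k]$ with $|I|\ge k/2$ and $|W|<(1-\ep)k$, the probability that $E(I)\subseteq W$ is at most $(1-\ep)^{(\ell-1)k/2}<4^{-k}$. There are at most $4^k$ such pairs.

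Take a constant $K\ge1$ such that $\Dep_{n,E}$ has size at most $n^K$, and the refutations in Proposition~\ref{prop:upper} have size at most $2^{Kk}n^{k+K}$. Writing $S=S(N)$, put
\[n=\lfloor N^{\ep/K}\rfloor,\qquad k=\lceil\log S/\log n\rceil.\]
Then $3\le k\le n^{o(1)}$ and $S\le n^k\le Sn$. For large $N$, the formula $\Dep_{n,E}$ has size at most $N$, and the two refutations have size at most $S^{1+3\ep}$. By Theorem~\ref{thm:lower}, its refutations of depth at most $1/\ep$ have size greater than $n^{(1-2\ep)k}\ge S^{1-2\ep}$.

Now let $\ep$ tend to $0$ so slowly with $N$ that these bounds remain valid. Let $F_N$ be $\Dep_{n,E}$, padded to size $\Theta(N)$ by positive unit clauses in new variables. The padding does not affect (ii), since we can substitute $\neg\bot$ for the new variables in a refutation.
\end{proof}

For example, every real number $\rho\ge1$ occurs as an exponent: there are $4$-CNFs whose smallest refutations have size $N^{\rho\pm o(1)}$ in every constant depth $d\ge d_0$.

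\subsection{Relativized bounded arithmetic}

Let $E_e=\{e\}$ for all $e$. Let $\dep(n,k)$ be the natural $\Delta_0(\alpha)$ formula saying that if $3\le k\le n$, then the assignment coded by $\alpha$ falsifies a clause of $\Dep_{n,E}$. Its quantifiers, and its queries to $\alpha$, are bounded by a fixed polynomial in~$n$. In Buss's language, it can be written as a $\hat\Sigma^b_1(\alpha)$ formula. The next theorem determines how large a number must exist for bounded induction to prove it.

\begin{Thm}\label{thm:arith}
\leavevmode
\begin{enumerate}
\item $I\Delta_0(\alpha)$ proves $y\ge n^k\to\dep(n,k)$, and $T^2_2(\alpha)$ proves $\dep(n,|y|)$.
\item Let $\theta(n,k,y)$ be a $\Delta_0$ formula without $\alpha$ such that $I\Delta_0(\alpha)$ proves $\theta(n,k,y)\to\dep(n,k)$. Then there is $\ep>0$ such that for all sufficiently large $n$, all $3\le k\le n^\ep$, and all $y\ge n$, the truth of $\theta(n,k,y)$ implies $y\ge n^{\ep k}$.
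\end{enumerate}
\end{Thm}
\begin{proof}
(i): Assume that $\alpha$ satisfies all clauses. With $A^j$ as in the proof of Proposition~\ref{prop:upper}, we show
\[\exists z<n^k\ \forall r<2M\ (A^jz)_r=0\]
by induction on~$j$. The inner formula speaks about the parity of $k$ bits, where $k$ is a length. Hence it is $\Delta_0(\alpha)$, it is computable in polynomial time with oracle $\alpha$, and its basic properties are provable in both theories. The witness starts as $\vec0$, follows the shifts, and is unchanged by row operations. At $j=T$, we contradict $A^T=a_1$. The induction formula is $\Sigma^b_2(\alpha)$, and $T^2_2$ proves that $n^{|y|}$ exists.

(ii): By the Paris--Wilkie translation~\cite{pw,book}, the instances of a bounded theorem of $I\Delta_0(\alpha)$ have Frege proofs of constant depth, and of size polynomial in the values of its free variables. So there are constants $d$ and $K$ such that $\Dep_{n,E}$ has a refutation of depth $d$ and size at most $y^K$ whenever $3\le k\le n\le y$ and $\theta(n,k,y)$ is true. If $n$ is large and $k\le n^\ep$ for a small enough $\ep$, Theorem~\ref{thm:lower} gives $y^K>n^{k/4}$. We may also take $\ep\le1/(4K)$.
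\end{proof}

\begin{Rem}
For a constant $e\ge1$, consider the $\forall\hat\Sigma^b_1(\alpha)$ sentence $\forall n\,\dep(n,|n|^e)$. It has a $T^2_2(\alpha)$ proof that uses numbers with $O(|n|^{e+1})$ bits. By \cite[Thm.~5.9 and \S7.2]{ej}, it even follows by one application of the $\hat\Pi^b_2(\alpha)$ induction rule. Part (ii) shows that induction for bounded formulas of arbitrary complexity cannot prove it using only numbers with $o(|n|^{e+1})$ bits.
\end{Rem}

\section{Conclusion}\label{sec:concl}

A bounded-depth refutation of a long chain of self-reductions has to contain a way of telling the two ends apart on average, at almost no extra cost in size. For such formulas, this reduces proof lower bounds to circuit lower bounds. We used it to show that the size hierarchy of bounded-depth Frege proofs is tight at all scales up to $2^{N^{o(1)}}$.

Our short refutations use $k$-DNFs. We do not know whether clauses would suffice for some other family.

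\begin{Que}
Does Theorem~\ref{thm:hier} hold with resolution in place of DNF-resolution?
\end{Que}

The proof of Theorem~\ref{thm:int} uses two features of bounded-depth formulas: their low average sensitivity, and the fact that a true disjunction has a first true disjunct. Both are lost in the presence of counting gates.

\begin{Que}
Is there an analogue of Theorem~\ref{thm:int} for bounded-depth proofs and circuits with modular counting gates?
\end{Que}

Finally, our arithmetical results are relativized. They do not settle whether the unrelativized hierarchy is strict, or whether $T^0_2$ proves more universal sentences than the base theory $\mathit{BTC}^0$ of~\cite{ej}.

\end{document}
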